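# How much of the cohomology of $\overline M_{g,n}$ is tautological? A transition at $n\asymp g^{5/3}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the total Betti number of $\overline M_{g,n}$, up to a factor $e^{O(g)}$, for all $g\ge2$ and all $n$. If $n\ge Cg^{5/3}$, boundary strata span almost all of the cohomology, and we give an asymptotic formula for its dimension that is uniform in $g$. If $n\le cg^{5/3}$, the tautological ring is an exponentially small part of the cohomology. We also prove that $\chi(\overline M_g)\sim e^{-2\pi^2}B_{2g}/(2g(2g-2))$.

## 1. Introduction

Cohomology has rational coefficients, and $\chi$ is the topological Euler characteristic of the coarse space. Put $\rho=e-2$. We study the following numbers.

- $b_{g,n}=\dim H^*(\overline M_{g,n})$, and $b^{\rm odd}_{g,n}$ is the dimension of the odd part.
- $r_{g,n}$ is the dimension of the tautological subring $RH^*(\overline M_{g,n})$.
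- $q_{g,n}$ is the codimension in $H^*(\overline M_{g,n})$ of the span of the fundamental classes of closed strata.

Thus $b^{\rm odd}_{g,n}\le b_{g,n}-r_{g,n}\le q_{g,n}$. Let $\gamma_g=\sum_G1/|\mathrm{Aut}\,G|$, summed over connected trivalent multigraphs with first Betti number $g$.

### Previous results

In genus zero, Keel [Ke] proved that $q_{0,n}=0$. Manin [Ma] summed over trees to express the Betti numbers through the critical point of a potential. He also recorded Zagier's estimate
$$b_{0,n+1}\sim\sqrt{e\rho/2\pi}\;n^{-3/2}\,n!\,\rho^{-n}.\tag{1}$$

For $g\ge2$, non-tautological classes exist once $2g+n\ge24$ [GP, vZ], and odd classes exist for large $g$ [Pi]. See [La] for a survey.

The best quantitative results concern **fixed** $g\ge2$ and $n\to\infty$. Choi and Kiem [CK] proved that $1-r_{g,n}/b_{g,n}$ has order $n^{-1/2}$, with constants depending on $g$. They also found the asymptotics of $b_{g,n}$ and the distribution of the Betti numbers by degree. Cotti [Co] obtained a full expansion of $\chi(\overline M_{g,n})$. Neither result is uniform in $g$.

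For large $g$, Harer and Zagier [HZ] showed that the open space $M_g$ has superexponentially large cohomology. They computed the orbifold Euler characteristics
$$\chi_{h,k}:=\chi^{\rm orb}(M_{h,k})=(-1)^k(2h-1)\frac{B_{2h}}{(2h)!}\,(2h+k-3)!.\tag{2}$$
For the compactification there are exact graph sums and recursions [GK, BH, WZ], but I know of no earlier large-genus asymptotics.

### New results

**Theorem A.** *There are absolute constants $0<c_*<C_*$ such that the following hold for all $g\ge2$ and $n\ge0$. All implied constants are absolute.*

*(a) If $n\ge C_*g^{5/3}$, then $q_{g,n}/b_{g,n}=O(\sqrt{g/n})$. Moreover, with $\alpha=\frac34+\frac{\rho}{60e}$ and $\beta=\sqrt{8e\rho^3}$,*
$$b_{g,n}=\frac{\gamma_g}{\beta^{g-1}}\cdot\frac{\bigl(n+\alpha(g-1)\bigr)^{(3g-5)/2}}{\Gamma\bigl(\frac{3g-3}2\bigr)}\cdot\frac{n!}{\rho^n}\,\Bigl(1+O\bigl(\sqrt{g/n}\bigr)\Bigr).$$

*(b) If $n\le c_*g^{5/3}$, then $r_{g,n}/b_{g,n}=O(e^{-g})$.*

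*(c) If $C_*g\le n\le c_*g^{5/3}$, then $b^{\rm odd}_{g,n}/b_{g,n}=\frac12+O(e^{-g})$.*

*(d) If $n\le C_*g^{5/3}$, then $b_{g,n}=e^{O(g)}g^{2g}\,n!\,\rho^{-n}$.*

So for large $g$ the tautological proportion passes from $0$ to $1$ while $n/g^{5/3}$ crosses a fixed interval. Across the same interval the odd proportion falls from $\frac12$ to $0$. Taking $n=0$ shows that almost none of the cohomology of $\overline M_g$ is tautological. We do not determine the proportions between $c_*g^{5/3}$ and $C_*g^{5/3}$.

**Theorem B.** *For fixed $n$ and $g\to\infty$,*
$$\chi(\overline M_{g,n})\sim e^{-2\pi^2}\chi_{g,n}.$$
*In particular, $\chi(\overline M_g)<0$ for all large even $g$.*

### Method

Counting strata greatly overestimates the cohomology, so we must keep the cancellations in Manin's sum over trees. Section 3 does this by bounding $q_{g,n}$ by *signed* graph sums in which the genus-zero weights are exact. Section 4 turns these into Feynman sums for Manin's potential. Section 5 removes the genus-zero cancellations by a change of variable that makes the potential exactly cubic. Sections 6 and 7 treat large genus.

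The exponent $5/3$ comes from comparing two contributions to $b_{g,n}\rho^n/n!$. Trivalent graphs contribute about $g^g(n/g)^{3g/2}$, and a single component of large genus contributes about $g^{2g}$.

## 2. Preliminaries

The letters $c,C$ denote positive absolute constants that may change from line to line. For a type $(h,k)$ we write $N=2h+k$, and we always assume $N\ge3$.

Stable graphs are connected and have labelled legs. Their automorphisms act on half-edges and fix the legs. A vertex $v$ has a type $(h_v,k_v)$, a number $N_v=2h_v+k_v$, and moduli spaces $M_v\subset\overline M_v$. In a graph of type $(h,k)$ we have $\sum_v(N_v-2)=N-2$. Hence there are at most $N$ vertices, and $\sum_vN_v\le3N$. There are at most $3h-3+k$ edges.

A *$j$-marked graph* $(G,\mathbf v)$ is a stable graph with an ordered list $\mathbf v=(v_1,\dots,v_j)$ of distinct vertices of positive genus. Sums over graphs and marked graphs run over isomorphism classes. We write $\mathrm{str}$ for the alternating trace on cohomology.

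We use the elementary inequalities
$$\frac{m!}{(m-j)!}\ge\Bigl(\frac me\Bigr)^j,\qquad\sum_{\substack{j_1+\dots+j_p=J\\ j_i\ge0}}\prod_i(2j_i)!\le C^p(2J)!,\qquad\sum_{\substack{d_1+\dots+d_p=D\\ d_i\ge1}}\prod_id_i!\le C^p(D-p+1)!.\tag{3}$$
The last two follow by induction from the case $p=2$.

We also use the *pairing formula*. Consider possibly disconnected graphs without legs, with $\ell$ edges and with ordered vertices of valences $k_1,k_2,\dots$. Their number, weighted by $1/|\mathrm{Aut}|$, is $(2\ell-1)!!/\prod_ik_i!$.

### Manin's series

The series $\varphi(t)=t+\sum_{n\ge2}b_{0,n+1}t^n/n!$ satisfies $(1+\varphi)\log(1+\varphi)=2\varphi-t$ [Ma, (0.9)]. Put $s=\log(1+\varphi)$. Then
$$t=T(s):=(2-s)e^s-2=s-\sum_{k\ge3}\frac{k-2}{k!}s^k,\qquad\varphi'(t)=\frac1{1-s}.\tag{4}$$
The inverse series $s(t)$ therefore has nonnegative coefficients. Since $T'(s)=(1-s)e^s$, Pringsheim's theorem shows that $s(t)$ converges for $|t|\le\rho$, with $s(\rho)=1$. On this disc $|s|\le1$ and $|1-s|\asymp|\rho-t|^{1/2}$.

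### Counting graphs

**Lemma 1.** *There are at most $C^NN!/h!$ stable graphs of type $(h,k)$. For each $j$, the sum of $\prod_vN_v!$ over $j$-marked graphs of this type is at most $C^NN!$.*

*Proof.* A spanning tree with its vertex genera can be chosen in at most $C^N$ ways, and the legs can be placed in at most $N^k$ ways. The remaining edges form a multiset of at most $h$ pairs of vertices. This gives at most $\binom{N^2+h}h\le(2N^2)^h/h!$ choices and proves the first claim.

For the second, cut the $b\le h$ edges outside a spanning tree, and replace the genus of each vertex $v$ by $2h_v$ new legs. The result is a stable genus-zero tree with $N$ legs and valences $N_v$. Label the new legs in the following order: the cut half-edges in consecutive pairs, then one genus leg at each of $v_1,\dots,v_j$, then the rest. This labelled tree and $b$ determine the marked graph.

The sum of $\prod_v(N_v-1)!$ over labelled trees counts plane trees with $N$ labelled leaves and at most $2N$ edges. It is therefore at most $C^NN!$. Finally, $\prod_vN_v\le2^{3N}$. ∎

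### Pure cohomology

Choose a graded $S_k$-invariant complement $W_{h,k}\subset H^*(\overline M_{h,k})$ to the kernel of restriction to $M_{h,k}$. We use three facts from Deligne's theory [De].

- This kernel is spanned by pushforwards along gluing maps.
- $W_{h,k}$ maps isomorphically onto the pure (lowest weight) part of $H^*(M_{h,k})$.
- Restriction from a smooth Deligne–Mumford stack to an open substack is surjective on pure parts.

By induction, as in [CLP], the first fact gives:
$$H^*(\overline M_{h,k})\text{ is spanned by the pushforwards of }\textstyle\bigotimes_vW_v\text{ over all stable graphs of type }(h,k).\tag{5}$$
By [Ke], $W_{0,k}$ is spanned by $1$.

**Lemma 2.** *For $h\ge1$ we have $\dim W_{h,k}\le C^h(2h)!\,(2h+2)^k$.*

*Proof.* The space $M_{h,1}\times\mathbb R_{>0}$ is a union of orbicells indexed by one-face ribbon graphs of genus $h$ with all valences at least $3$ [Ha]. Such a graph has fewer than $6h$ edges, and cutting $2h$ suitable edges leaves a plane tree. So the number of cells is at most $C^h(4h-1)!!$. Consequently
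$$\dim H^*(M_{h,1},L)\le C^h(2h)!\,\operatorname{rk}L$$
for every rational local system $L$. This holds first with compact supports, and then without them by duality.

For $k\ge1$, the stack $M_{h,k}$ is open in the $(k-1)$-fold fibre power of the universal curve over $M_{h,1}$. The Leray spectral sequence bounds the total Betti number of this fibre power by $C^h(2h)!(2h+2)^{k-1}$. Surjectivity on pure parts proves the claim. For $k=0$, use the injectivity of $H^*(M_h)\to H^*(M_{h,1})$. ∎

### Vertex functions

Let $\sigma\in S_k$ act on the first $k$ markings, and define
$$X_{h,k}(\sigma;s)=\sum_{m\ge0}\mathrm{str}\bigl(\sigma\mid H_c^*(M_{h,k+m})\bigr)\frac{\varphi^m}{m!},\qquad Y_{h,k}(\sigma;s)=\sum_{m\ge0}\mathrm{tr}\bigl(\sigma\mid W_{h,k+m}\bigr)\frac{\varphi^m}{m!}.$$
Here $\varphi=e^s-1$. In $Y$ we assume $h\ge1$ and take the ordinary trace.

**Lemma 3.** *Both series are entire functions of $s$. For $|s|\le2$ they are bounded by $C^NN!$, and*
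$$X_{h,k}(\sigma;s)=\mathbf 1_{\sigma=1}\,\chi_{h,k}\,e^{(2-N)s}+O\bigl(C^N\sqrt{N!}\bigr).\tag{6}$$
*The error term vanishes if $h=0$ and $\sigma=1$.*

*Proof.* For $Y$, use Lemma 2 and $(2h+2)^k\le k!\,e^{2h+2}$.

For $X$ we follow the method of [HZ, Go]. The alternating trace of $\sigma$ is the Euler characteristic of its fixed locus in the coarse space. This equals the orbifold Euler characteristic of the stack $I_m$ of $(k+m)$-pointed curves with an automorphism $\theta$ inducing $\sigma$. Indeed, over a fixed point the choices of $\theta$ form a torsor under the automorphism group of the pointed curve.

The fibre of $I_m\to I_0$ is the configuration space of $m$ points in the fixed set of $\theta$ on the $k$-punctured curve. If this fixed set has Euler characteristic $f$, the fibre has Euler characteristic $m!\binom fm$. Hence
$$X_{h,k}(\sigma;s)=\sum_Z\chi^{\rm orb}(Z)\,e^{f_Zs},$$
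where $Z$ runs over the components of $I_0$. The locus $\theta=1$ gives the main term of (6). It is all of $I_0$ if $h=0$ and $\sigma=1$.

Now let $\theta$ have order $d\ge2$, so that $0\le f\le2h+2$. Suppose the quotient curve has genus $h'$, with $k'$ images of marked points and $r$ further branch points of indices $m_i\ge2$. Riemann–Hurwitz gives
$$N-2=d\Bigl(2h'-2+k'+\sum_{i=1}^r(1-1/m_i)\Bigr).$$
Therefore $d\le42N$, $\;2h'+k'\le1+N/2$, and $N':=2h'+k'+r\le4+2N/d$.

The locus with given $(d,h',r)$ is a finite covering of $[M_{h',k'+r}/S_r]$. A point of the fibre is determined by a monodromy homomorphism to $\mathbb Z/d$ and one point in each marked orbit. So the degree is at most $d^{2N'}\le C^N$. By (2),
$$|\chi_{h',k'+r}|/r!\le C\,2^{N'}(2h'+k')!\le C^N\sqrt{N!}.$$
There are $O(N^3)$ triples $(d,h',r)$, which proves (6). The bound on $X$ follows from (6) and (2). ∎

## 3. Bounding $q_{g,n}$ by signed graph sums

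Fix $g\ge2$. Summing over $j$-marked graphs of type $(g,n)$, define
$$E_j(n)=\sum_{(\Gamma,\mathbf v)}\frac1{|\mathrm{Aut}(\Gamma,\mathbf v)|}\sum_{\tau\in\mathrm{Aut}(\Gamma,\mathbf v)}\mathrm{tr}\Bigl(\tau\Bigm|\bigotimes_iW_{v_i}\Bigr)\,\mathrm{str}\Bigl(\tau\Bigm|H_c^*\bigl(\textstyle\prod_{v\notin\mathbf v}M_v\bigr)\Bigr).$$

**Proposition 4.** *We have $E_0(n)=\chi(\overline M_{g,n})$ and $q_{g,n}\le\sum_{j=1}^g2^{j-1}E_j(n)$.*

*Proof.* Call a marked graph *reduced* if every edge meets a marked vertex. Consider the sum of coinvariant spaces
$$V_j=\bigoplus_{\substack{(\Gamma,\mathbf v)\text{ reduced,}\\ j\text{-marked}}}\Bigl(\bigotimes_iW_{v_i}\otimes H^*\bigl(\textstyle\prod_{v\notin\mathbf v}\overline M_v\bigr)\Bigr)_{\mathrm{Aut}(\Gamma,\mathbf v)}.$$
Then $V_0=H^*(\overline M_{g,n})$, and $V_j=0$ for $j>g$. Grade $V_j$ by the parity of the last factor only. This is well defined because automorphisms fix each $v_i$.

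Each summand is the cohomology of the stack $[\prod_{v\notin\mathbf v}\overline M_v/\mathrm{Aut}(\Gamma,\mathbf v)]$ with coefficients in $\bigotimes_iW_{v_i}$. The strata of this stack correspond to the marked graphs that yield $(\Gamma,\mathbf v)$ when all edges not meeting $\mathbf v$ are contracted. Additivity of the Euler characteristic gives
$$\dim V_j^{\rm even}-\dim V_j^{\rm odd}=E_j(n).\tag{7}$$

Let $U_j\subset V_j^{\rm even}$ be spanned by the tensors that have a stratum class at every unmarked vertex. We claim that $V_{j+1}$ surjects onto $V_j/U_j$.

To define the map, remove the mark from $v_{j+1}$ and include $W_{v_{j+1}}$ in $H^*(\overline M_{v_{j+1}})$. Then contract all edges not meeting $v_1,\dots,v_j$, and push forward along the gluing map. These operations are equivariant, so they descend to coinvariants.

To prove surjectivity, apply (5) at every unmarked vertex in a summand of $V_j$. If all the new vertices have genus zero, the resulting tensor lies in $U_j$. Otherwise, call one new vertex of positive genus $v_{j+1}$. Contract, and push forward along, only the edges that do not meet $v_1,\dots,v_{j+1}$. This produces a preimage in $V_{j+1}$, proving the claim.

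It follows that $q_{g,n}\le\dim V_1$ and $\dim V_j^{\rm odd}\le\dim V_{j+1}$. By (7),
$$\dim V_j\le E_j(n)+2\dim V_{j+1}.$$
Iterate this inequality, starting from $j=1$. ∎

With $t=T(s)$, define
$$\Phi(s,u)=\sum_{n,j}E_j(n)\frac{t^n}{n!}\frac{u^j}{j!},\qquad P(s)=\Phi(s,0),\qquad Q(s)=\sum_{j=1}^g2^{j-1}\partial_u^j\Phi(s,0).$$
Since $b_{g,n}=\chi(\overline M_{g,n})+2b_{g,n}^{\rm odd}$, Proposition 4 gives
$$q_{g,n}\le n![t^n]Q,\qquad n![t^n]P\le b_{g,n}\le n![t^n](P+2Q).\tag{8}$$

## 4. Summing over markings and automorphisms

For scalars $a=(a_{h,k})$ and $x$, define the Feynman sum
$$F_g(a;x)=\sum_{G\text{ of type }(g,0)}\frac{x^{\#\text{edges}}}{|\mathrm{Aut}\,G|}\prod_va_{h_v,k_v}.$$
Write $e_h(u)=\sum_{j=0}^h|u|^j/j!$.

**Proposition 5.** *There are functions $a_{h,k}(s,u)$, entire in $s$ and polynomial in $u$, such that*
$$\Phi(s,u)=F_g\bigl(a;(1-s)^{-1}\bigr)$$
*for every $g\ge2$. For $|s|\le2$ they satisfy*
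$$a_{0,k}=\chi_{0,k}\,e^{(2-k)s},\tag{9}$$
$$|a_{h,k}(s,u)|\le C^NN!\,e_h(u),\tag{10}$$
$$a_{h,k}(s,0)=\chi_{h,k}\,e^{(2-N)s}+O\bigl(C^NN!/\sqrt{h!}\bigr).\tag{11}$$

*Proof.* **Step 1: cores.** This decomposition is also used in [CK, Co]. Forgetting the legs of $\Gamma$ and stabilizing gives its *core* $G$, a graph of type $(g,0)$ that contains all vertices of positive genus. One recovers $\Gamma$ by subdividing the edges of $G$ with genus-zero vertices and then attaching rooted stable trees to vertices. A single leg counts as a tree, and each subdividing vertex receives at least one tree.

These decorations of $G$ have no automorphisms of their own. We may therefore sum first over $(G,\mathbf v)$ and $\tau\in\mathrm{Aut}(G,\mathbf v)$, with weight $1/|\mathrm{Aut}(G,\mathbf v)|$, and then over the $\tau$-invariant decorations.

Every tree contains a labelled leg, so $\tau$ fixes it pointwise. The sum over all possibilities for one tree is $\varphi(t)$. Thus the sum over invariant decorations is a product $\omega(G,\mathbf v,\tau)$ of the following factors.

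- A fixed vertex $v$ contributes $Y_v(\tau;s)$ if it is marked, and $X_v(\tau;s)$ otherwise.
- An orbit of $l\ge2$ vertices carries no trees. It contributes $X_v(\tau^l;0)$, for any $v$ in the orbit.
- An edge with both half-edges fixed, which we call a *fixed edge*, contributes
$$\Bigl(1-\sum_{m\ge1}\chi_{0,m+2}\frac{\varphi^m}{m!}\Bigr)^{-1}=\frac1{1-s}.$$
- An edge whose half-edges are exchanged has at most one subdividing vertex. The alternating trace of a transposition on $H_c^*(M_{0,m+2})$ is $1$ for $m=1,2$ and $0$ for $m\ge3$. So this edge contributes $1+\varphi+\varphi^2/2$.
- Every other edge contributes $1$.

**Step 2: clusters.** A *cluster* is a marked stable graph, possibly with legs, together with an automorphism that has no fixed edge. Define its weight $\omega$ by the same product. Put
$$a_{h,k}=\sum_{j=0}^h\frac{u^j}{j!}\sum_{\substack{(H,\mathbf v)\ j\text{-marked}\\\text{of type }(h,k)}}\frac1{|\mathrm{Aut}(H,\mathbf v)|}\sum_{\substack{\tau\text{ without}\\\text{fixed edges}}}\omega(H,\mathbf v,\tau).$$
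Division by $j!$, here and in $\Phi$, amounts to leaving the marked vertices unordered.

Cut all fixed edges of $(G,\mathbf v,\tau)$. Each resulting component is preserved by $\tau$, because it has a fixed leg or is all of $G$. So each component is a cluster. Conversely, any stable graph with a cluster inserted at each vertex gives such a triple. This correspondence is an equivalence of groupoids, and the weights multiply. Hence $\Phi=F_g(a;(1-s)^{-1})$.

**Step 3: bounds.** A stable genus-zero graph with labelled legs has no nontrivial automorphisms. So a genus-zero cluster is a single vertex, and (9) follows from Lemma 3. In general $|\omega|\le C^N\prod_vN_v!$, and Lemma 1 gives (10).

For (11), the cluster without edges contributes $X_{h,k}(1;s)$, which is estimated in (6). In any other cluster, each vertex is either moved by $\tau$ or has a half-edge that is moved. Lemma 3 then gives $|\omega|\le C^N\prod_v\sqrt{N_v!}$ when there are no marks. By Cauchy–Schwarz and Lemma 1, these clusters contribute at most $C^N\sqrt{(N!/h!)\,N!}$. ∎

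## 5. Many marked points

### Perturbing trivalent graphs

By the pairing formula, the weighted number of possibly disconnected trivalent graphs on $2g-2$ vertices is
$$\gamma_g^\bullet=\frac{(6g-7)!!}{6^{2g-2}(2g-2)!}.$$
It is classical that $\gamma_g\sim\frac1{2\pi}(3/2)^{g-1}(g-2)!$; see [Co] for a proof. Stirling's formula gives the same asymptotics for $\gamma_g^\bullet$. Thus $\gamma_g\asymp\gamma_g^\bullet=e^{O(g)}g^g$.

**Lemma 6.** *If $a_{0,3}=1$, then*
$$|F_g(a;x)-\gamma_gx^{3g-3}|\le C\gamma_g|x|^{3g-3}(e^\eta-1),\qquad\eta=\sum_{\substack{h\le g\\(h,k)\ne(0,3)}}\frac{|a_{h,k}|}{k!}\Bigl(\frac C{|x|}\Bigr)^{3h-3+k}g^{1-h}.$$
*Suppose also that $a$ satisfies a bound of the form (10), that $|u|\le4g$, and that $1/|x|\le cg^{-1/3}$ with $c$ small enough. Then the terms with $h\ge1$ contribute at most $C(1+|u|)/|x|$ to $\eta$.*

*Proof.* Consider graphs whose vertices of type other than $(0,3)$ have types $(h_i,k_i)$, for $1\le i\le p$. Put
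$$D=\sum_i(3h_i-3+k_i),\qquad D'=\sum_i(2h_i-2+k_i)\le2D.$$
Such a graph has $\ell=3g-3-D$ edges and $m=2g-2-D'$ vertices of type $(0,3)$. By (3),
$$\frac{(2\ell-1)!!}{6^mm!}\le\gamma_g^\bullet\,(C/g)^D(12g)^{D'}\le\gamma_g^\bullet\,C^D\prod_ig^{1-h_i}.$$
Multiply by $|x|^\ell\frac1{p!}\prod_i|a_{h_i,k_i}|/k_i!$, and sum over the types and over $p\ge1$. By the pairing formula, this proves the first claim.

For $1\le h\le g$ and $|u|\le4g$ we have
$$e_h(u)\le1+|u|\sum_{i<h}\frac{(4g)^i}{i!}\le(1+|u|)\,e^{4h}(g/h)^{h-1}.$$
Also $N!/k!\le C^Nh^{2h-2}$. Put $\delta=1/|x|$. The $(h,k)$ term of $\eta$ is then at most
$$(1+|u|)\,C^Nh^{h-1}\delta^{3h-3+k}.$$
For $h=1$ we have $k\ge1$, so these terms sum to $(1+|u|)O(\delta)$. The terms with $h\ge2$ sum to at most
$$C(1+|u|)\sum_{h=2}^g(Ch\delta^3)^{h-1}.$$
This is $(1+|u|)O(\delta^3)$ once $Cg\delta^3\le\frac12$. ∎

Applied directly to the weights (9), Lemma 6 loses a factor $\exp O(g|1-s|)$, which comes from the genus-zero vertices. The next step removes this loss.

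### Making Manin's potential cubic

Manin's potential is
$$S(\phi,t)=\int_0^\phi\bigl(t+(1+y)\log(1+y)-2y\bigr)\,dy.$$
Put $A_h(y)=\sum_ka_{h,k}y^k/k!$ and $x=(1-s)^{-1}$. For $t=T(s)$ and $\varphi=e^s-1$, equations (2) and (9) give
$$S(\varphi+y,t)-S(\varphi,t)=-\frac{y^2}{2x}+A_0(y).$$

At $(\phi,t)=(e-1,\rho)$ we have $S_\phi=S_{\phi\phi}=0$, $S_{\phi\phi\phi}\ne0$ and $S_{\phi t}\ne0$. Under these conditions the Chester–Friedman–Ursell theorem [CFU] provides, near this point, holomorphic functions $\xi(\phi,t)$, $\zeta(t)$ and $S_0(t)$ with $\xi_\phi\ne0$ and
$$S=\xi^3/6-\zeta(t)\,\xi/2+S_0(t).$$

Put $\lambda(s)=-\xi(e^s-1,T(s))$. This function has a simple zero at $s=1$. Moreover $\lambda^2=\zeta(t)$, because $\varphi$ is a critical point of $S$. The coordinate $w=\xi+\lambda$ gives a substitution $y=y(w)$ with $y(0)=0$ and
$$-\frac{y^2}{2x}+A_0(y)=-\frac{\lambda w^2}2+\frac{w^3}6.\tag{12}$$
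For all $s$ near $1$, the function $y(w)$ is holomorphic on one fixed disc. On that disc $|y(w)|\le C|w|$ and $|\log(y'(w)/y'(0))|\le C$.

We now compute $\lambda$. For real $t$ slightly less than $\rho$, the potential has two nearby critical points $\phi_-=\varphi<\phi_+$. The cubic form shows that
$$S(\phi_-,t)-S(\phi_+,t)=\tfrac23\lambda^3.$$
The $t$-derivative of the left side is $\phi_--\phi_+$. Write $\rho-t=ep^2/2$ with $p>0$. Solving $S_\phi=0$ gives
$$1+\phi_\pm=e\bigl(1\pm p+p^2/6\mp p^3/72+\cdots\bigr).$$
Integrating, we obtain $\lambda^3=e^2p^3(1-p^2/120+O(p^4))$. With $t=\rho e^{-z}$ this becomes
$$\lambda^3=\beta z^{3/2}\exp\bigl(-\alpha z+O(z^2)\bigr).\tag{13}$$
Since $\lambda^6=\zeta^3$ is holomorphic in $z$, (13) holds for all small $z$ with $\operatorname{Re}z>0$.

**Proposition 7.** *Let $\varepsilon_g=c_0g^{-1/3}$, where $c_0$ is a small absolute constant.*

*(i) If $0<|1-s|\le\varepsilon_g$, then*
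$$P=\gamma_g\lambda^{3-3g}\bigl(1+O(|1-s|)\bigr),\qquad Q=\gamma_g\lambda^{3-3g}\,O(|1-s|).$$

*(ii) If $|s|\le2$ and $|1-s|\ge\varepsilon_g$, then $|P|+|Q|\le(Cg)^{2g}$.*

*Proof.* (i) Wick's theorem (see [GK]) gives the formal identity
$$\exp\sum_{g\ge2}F_g(a;x)\hbar^{g-1}=\int\exp\Bigl(-\frac{y^2}{2x\hbar}+\sum_{h\ge0}\hbar^{h-1}A_h(y)\Bigr)\frac{dy}{\sqrt{2\pi x\hbar}}.$$
The right side is defined by expanding and taking Gaussian moments. Such formal integrals obey the change-of-variables rule. Indeed, at each order in $\hbar$ the rule is an algebraic identity in finitely many Taylor coefficients, and for real data with $x>0$ it follows from Laplace's method.

Substitute (12), and note that $y'(0)^2=\lambda x$. We obtain $\Phi=F_g(\tilde a;1/\lambda)$, where the new vertex weights have generating functions
$$\tilde A_0=\frac{w^3}6,\qquad\tilde A_1=A_1(y(w))+\log\frac{y'(w)}{y'(0)},\qquad\tilde A_h=A_h(y(w))\quad(h\ge2).$$
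By (10), $|\tilde A_h|\le C^h(2h)!\,e_h(u)$ on a fixed small disc for all $h\ge1$. Cauchy's estimates show that $\tilde a$ also satisfies a bound of the form (10).

Now $\eta$ has no genus-zero terms. So for $|u|\le4g$, Lemma 6 gives
$$|\Phi(s,u)-\gamma_g\lambda^{3-3g}|\le C\gamma_g|\lambda|^{3-3g}\bigl(e^{C(1+|u|)|1-s|}-1\bigr).$$
Setting $u=0$ proves the claim for $P$. For $1\le j\le g$, Cauchy's estimate on $|u|=4j$ gives
$$|\partial_u^j\Phi(s,0)|\le C\,4^{-j}\gamma_g|\lambda|^{3-3g}\bigl(e^{Cj|1-s|}-1\bigr).$$
Multiplying by $2^{j-1}$ and summing proves the claim for $Q$, provided $c_0$ is small.

(ii) Put $a^+_{h,k}=N!\,e_h(u)/6$, so that $a_{0,3}^+=1$. By (10), $|a_{h,k}|\le C^{N-2}a^+_{h,k}$. Hence
$$|\Phi|\le C^{2g-2}F_g(a^+;1/\varepsilon_g).$$
For $|u|\le4g$, Lemma 6 applies to the right side with $\eta=O(g)$. Thus $|\Phi|\le C^g\gamma_g\varepsilon_g^{3-3g}\le(Cg)^{2g}$. Apply the same Cauchy estimates in $u$. ∎

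### Proof of Theorem A(a)

First let $g\ge3$. Put
$$\mu=\tfrac32(g-1),\qquad\nu=n+\alpha(g-1),\qquad z_0=\mu/\nu.$$
We extract coefficients on the circle $t=\rho e^{-z}$, where $z=z_0+i\theta$:
$$\rho^n[t^n]P=\frac1{2\pi}\int_{-\pi}^\pi P\,e^{nz}\,d\theta,$$
and likewise for $Q$. On this circle $|1-s|\asymp|z|^{1/2}$.

Let $P_0=\gamma_g\beta^{1-g}z^{-\mu}e^{\alpha(g-1)z}$. We claim that on the whole circle
$$|P-P_0|+|Q|\le C|z|^{1/2}|P_0|+(Cg)^{2g}.\tag{14}$$
Where $|1-s|\le\varepsilon_g$, we have $g|z|^2=O(|z|^{1/2})$, so (14) follows from (13) and Proposition 7(i). Elsewhere $|z|\ge cg^{-2/3}$. There $|P_0|\le(Cg)^{2g}$, and Proposition 7(ii) applies.

Laplace's formula for $1/\Gamma$ and Stirling's formula give
$$\mathsf M:=\frac1{2\pi}\int_{\mathbb R}P_0e^{nz}\,d\theta=\gamma_g\beta^{1-g}\frac{\nu^{\mu-1}}{\Gamma(\mu)}\asymp\gamma_g\beta^{1-g}e^\mu z_0^{1-\mu}\mu^{-1/2}.$$
Since $\mu\ge3$,
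$$\int_{\mathbb R}|z|^{1/2-\mu}d\theta=z_0^{3/2-\mu}\int_{\mathbb R}(1+y^2)^{1/4-\mu/2}dy\le Cz_0^{3/2-\mu}\mu^{-1/2}.$$
So the first error term in (14) contributes $O(z_0^{1/2}\mathsf M)$.

The second error term, and the range $|\theta|>\pi$ in the integral for $\mathsf M$, contribute at most $(Cg)^{2g}$. Relative to $\mathsf M$, this is at most
$$C^gg^gz_0^{\mu-1}=z_0^{1/2}\cdot C^gg^2\bigl(gz_0^{3/2}\bigr)^{g-2}.$$
If $n\ge C_*g^{5/3}$, then $gz_0^{3/2}\le2C_*^{-3/2}$. For large $C_*$ the displayed quantity is therefore $O(z_0^{1/2})$. We conclude that
$$\rho^n[t^n]P=\mathsf M\bigl(1+O(\sqrt{g/n})\bigr),\qquad\rho^n[t^n]Q=O\bigl(\mathsf M\sqrt{g/n}\bigr).\tag{15}$$

Now let $g=2$. The functions $P$ and $Q$ are meromorphic in $s$, and near $t=\rho$ the function $1-s$ is holomorphic in $(1-t/\rho)^{1/2}$. By Proposition 7, both $Q$ and $P-\gamma_2\beta^{-1}(1-t/\rho)^{-3/2}$ have the form
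$$\text{const}\cdot(1-t/\rho)^{-1}+O\bigl(|1-t/\rho|^{-1/2}\bigr)\qquad(|t|<\rho).$$
Their coefficients are $O(\rho^{-n})$, so (15) holds in this case too.

Together, (8) and (15) prove Theorem A(a). ∎

## 6. Large genus

**Proposition 8.** *For $|s|\le2$ with $s\ne1$ we can write*
$$P(s)=\chi_{g,0}\,e^{(2-2g)s}\sum_{\ell=0}^{3g-3}\frac{f_{g,\ell}(s)}{(1-s)^\ell},\qquad|f_{g,\ell}(s)|\le C^{\ell+1}(\ell!)^{-1/3}.$$
*For fixed $\ell$ and $g\to\infty$, $f_{g,\ell}(s)\to(-2\pi^2)^\ell/\ell!$ uniformly in $s$.*

*Proof.* Put $\hat a_{h,k}=e^{(N-2)s}a_{h,k}(s,0)$. Define $\chi_{g,0}f_{g,\ell}$ as the coefficient of $x^\ell$ in $F_g(\hat a;x)$. The formula for $P$ then follows from Proposition 5.

Recall that $B_{2h}/(2h)!\sim2(-1)^{h+1}(2\pi)^{-2h}$. By (2) and (11),
$$|\chi_{g,0}|\asymp(2\pi)^{-2g}(2g-2)!,\qquad|\hat a_{h,k}|\le C^{k+1}(2\pi)^{-2h}(N-2)!.$$
In the second bound, the factor $1/\sqrt{h!}$ from (11) absorbs every exponential in $h$.

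A graph with $\ell$ edges has at most $\ell+1$ vertices, and $\sum_vh_v\ge g-\ell$. Therefore
$$|f_{g,\ell}|\le\frac{C^{\ell+1}}{(2g-2)!}\sum_{G\text{ with }\ell\text{ edges}}\frac{\prod_v(N_v-2)!}{|\mathrm{Aut}\,G|}.\tag{16}$$
This gives the bound for $\ell=0$. For $\ell\ge1$, put $y=\ell/(6g)\le\frac12$. Then
$$\sum_{k\ge3}(k-2)!\frac{y^k}{k!}\le y^3,\qquad\sum_{k\ge0}(2h-2+k)!\frac{y^k}{k!}=\frac{(2h-2)!}{(1-y)^{2h-1}}\le(2h-2)!\,e^{4hy}\quad(h\ge1).$$

Consider graphs with $m$ vertices of genus zero and $p$ vertices of positive genera $h_1,\dots,h_p$. Then $3m\le2\ell$ and $\sum_i(h_i-1)=g-1-(\ell-m)$. Apply the pairing formula, insert the factor $1=y^{-2\ell}\prod_vy^{k_v}$, and sum freely over the valences. By (3), these graphs contribute to the sum in (16) at most
$$C^\ell\frac{(2\ell-1)!!}{m!}\,y^{3m-2\ell}\,\bigl(2g-2-2(\ell-m)\bigr)!\le C^\ell(2g-2)!\,\frac{\ell^{3m-\ell}}{m!\,g^m}.$$
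Since $\ell^m/m!\le e^\ell$ and $g\ge\ell/3$, this is at most
$$C^\ell(2g-2)!\,\ell^{m-\ell}\le C^\ell(2g-2)!\,\ell^{-\ell/3}.$$
Summing over $m,p\le\ell+1$ proves the bound on $f_{g,\ell}$.

Now fix $\ell$. If vertex genera are ignored, there are finitely many graphs with $\ell$ edges. By the last inequality in (3), those with at least two vertices contribute $O_\ell(1/g)$ to (16). The graph with one vertex contributes
$$\frac{\hat a_{g-\ell,2\ell}}{2^\ell\,\ell!\,\chi_{g,0}}$$
to $f_{g,\ell}$. By (2) and (11), this tends to $(-4\pi^2)^\ell/(2^\ell\ell!)$. ∎

### Proof of Theorem B

By Proposition 8 and dominated convergence,
$$P(s)\,e^{(2g-2)s}/\chi_{g,0}\longrightarrow\exp\bigl(-2\pi^2/(1-s)\bigr)$$
uniformly on $|s|\le\frac12$. Hence all derivatives at $0$ converge as well.

We have $s=t+O(t^2)$. In the $n$-th $t$-derivative of $P$ at $0$, the leading term in $g$ arises when every derivative falls on $e^{(2-2g)s}$. Thus
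$$\chi(\overline M_{g,n})\sim e^{-2\pi^2}(-2g)^n\chi_{g,0}\sim e^{-2\pi^2}\chi_{g,n}.\qquad∎$$

## 7. Proof of Theorem A(b), (c) and (d)

We use repeatedly the following consequence of (4):
$$T(s)\ge\rho\,e^{-C(1-s)^2}\qquad(\tfrac12\le s\le1).\tag{17}$$

### A lower bound for $b_{g,n}$

For $n\ge2$, restrict cohomology to the divisor $\overline M_{g,1}\times\overline M_{0,n+1}$. The image is a subring. It contains the pullback of $H^*(\overline M_g)$, and this pullback is injective. It also contains the boundary divisors of $\overline M_{0,n+1}$, which generate the cohomology of that factor [Ke]. Hence $b_{g,n}\ge b_{g,0}\,b_{0,n+1}$. Also $b_{g,1}\ge b_{g,0}$.

Theorem B gives $b_{g,0}\ge c|\chi_{g,0}|$ for all $g\ge2$. Using (1), we obtain
$$b_{g,n}\ge c\,|\chi_{g,0}|\,(n+1)^{-3/2}\,n!\,\rho^{-n},\qquad|\chi_{g,0}|=e^{O(g)}g^{2g}.\tag{18}$$

### Part (d)

The lower bound is (18). By (8), the series $P+2Q$ has nonnegative coefficients in $t$. Evaluate it at $s=1-\varepsilon_g$. Proposition 7(ii) and (17) give
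$$b_{g,n}\le(Cg)^{2g}e^{Cng^{-2/3}}\,n!\,\rho^{-n}.$$
For $n\le C_*g^{5/3}$ this is the required upper bound. ∎

### Part (b)

The tautological ring is spanned by pushforwards of products of $\kappa,\psi$-monomials over stable graphs [GP]. Decompose each graph as in Step 1 of Proposition 5. Contract each attached tree to a single vertex or leg. Contract each nonempty chain of subdividing vertices, together with its trees, to a single vertex.

We obtain a spanning set in which the core vertices carry monomials, and the other vertices carry elements of fixed bases of $H^*(\overline M_{0,i})$. The generating function for one tree is $\varphi$. The generating function for one core edge is $\varphi'=(1-s)^{-1}$.

On $\overline M_{h,k+m}$ there are at most $C^{N+m}$ monomials of degree at most $3h-3+k+m$. So, coefficient by coefficient,
$$\sum_nr_{g,n}\frac{t^n}{n!}\le\sum_{G\text{ of type }(g,0)}(1-s)^{-\#\text{edges}}\prod_vC^{N_v}e^{C\varphi}.$$
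By Lemma 1 there are at most $(Cg)^g$ graphs $G$. Evaluate at $1-s=\frac12\sqrt{g/(n+g)}$ and use (17). For all $n$ this gives
$$r_{g,n}\le(Cg)^g(1+n/g)^{3g/2}\,n!\,\rho^{-n}.$$
Dividing by (18), we get
$$\frac{r_{g,n}}{b_{g,n}}\le(n+1)^{3/2}\Bigl[C\bigl(g^{-2/3}+ng^{-5/3}\bigr)^{3/2}\Bigr]^g.$$
If $n\le c_*g^{5/3}$ with $c_*$ small, the expression in square brackets is at most $e^{-2}$ for all large $g$. For bounded $g$ the claim is trivial. ∎

### Part (c)

Since $\chi(\overline M_{g,n})=b_{g,n}-2b^{\rm odd}_{g,n}$, it suffices to prove that $|\chi(\overline M_{g,n})|=O(e^{-g}b_{g,n})$. We may assume that $g$ is large. Proposition 8 implies
$$|P(s)|\le C\,|\chi_{g,0}|\,|e^{(2-2g)s}|\,\exp\bigl(C|1-s|^{-3}\bigr).$$
Put $s_0=1-Kg^{-1/3}$. Choose the absolute constant $K$ so large that the last factor is at most $e^{g/4}$ on the circle $|s|=s_0$. For large $g$ we have $s_0\ge7/8$.

By (4), $|T(s)|\ge T(|s|)>0$ for $0<|s|\le1$. Hence
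$$\frac{\chi(\overline M_{g,n})}{n!}=\frac1{2\pi i}\oint_{|s|=s_0}\frac{P(s)\,T'(s)}{T(s)^{n+1}}\,ds.$$
Write $s=s_0e^{i\theta}$ with $|\theta|\le\pi$. Taking the real part of $T(s)/s$ in (4) gives
$$|T(s)|\ge T(s_0)+c(1-\cos2\theta)+c(1-\cos3\theta)\ge T(s_0)\,e^{c\theta^2}.$$
Also $|e^{(2-2g)s}|\le e^{(2-2g)s_0+g\theta^2}$. So for $n\ge C_*g$, with $C_*$ large,
$$\bigl|e^{(2-2g)s}\,T(s)^{-n}\bigr|\le Ce^{-7g/4}\,T(s_0)^{-n}.$$
If $n\le c_*g^{5/3}$ and $c_*$ is small, (17) gives $T(s_0)^{-n}\le e^{g/4}\rho^{-n}$. Altogether,
$$|\chi(\overline M_{g,n})|\le Ce^{-5g/4}\,|\chi_{g,0}|\,n!\,\rho^{-n}.$$
Comparison with (18) completes the proof. ∎
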